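\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The $\mu$--constant problem and compactified Milnor fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a family of isolated complete intersection surface singularities with constant Milnor number is topologically trivial. Dimension two was left open by L\^e--Ramanujam and Parameswaran, and was recently settled for hypersurfaces. Our argument applies to arbitrary normal surface singularities: a family with rationally acyclic nearby fiber, whose only singular point is not a quotient singularity, has a simultaneous good resolution. The proof compactifies the nearby fiber and compares its Euler characteristic with the canonical class of the compactification.
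\end{abstract}

\maketitle

The question below goes back to L\^e and Ramanujam \cite{LR} and is known as the $\mu$--constant problem:

\bigskip

\begin{center}
\begin{minipage}{33em}
\emph{Let $X_t$ be a holomorphic family of isolated complete intersection singularities whose Milnor number does not depend on $t$. Do all the $X_t$ have the same topological type?}
\end{minipage}
\end{center}

\bigskip

When $\dim X_t\ne 2$, an affirmative answer was given by L\^e and Ramanujam for hypersurfaces and by Parameswaran \cite{Par} in any codimension. In high dimensions their proofs apply the $h$--cobordism theorem to a cobordism between the links of $X_0$ and $X_t$. For surfaces, this cobordism is a four-dimensional homology cobordism, and homology alone does not make it a product.

The surface case has been studied through the topology of the links, see Perron and Shalen \cite{PS}, and through simultaneous resolution, following Teissier \cite{Teissier}. Laufer \cite{Laufer}, Koll\'ar and Shepherd-Barron \cite{KSB}, and Okuma \cite{Okuma} constructed simultaneous resolutions assuming that a numerical invariant of the resolution stays constant. In September 2026, the preprint \cite{OpenAI} announced the topological right-triviality of $\mu$--constant families of hypersurfaces in $\C^3$. To our knowledge, the problem has remained open for surfaces of higher codimension.

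In this paper, we solve it in every codimension (Theorem \ref{T:icis}). We deduce this from a result about all normal surface singularities, which need not be Gorenstein or smoothable (Theorem \ref{T:main}). We claim no priority for hypersurfaces. We do not use \cite{OpenAI} and have not compared our proof with the one given there.

Our construction resembles one of Lee, Libgober and Saveliev \cite{LLS}. To compute the instanton homology of a Brieskorn--Hamm link, they compactify the Milnor fiber in a weighted projective space and read the answer off the canonical class of the resulting orbifold surface. In Section \ref{S:compact}, we compactify the cobordism between the two links. There are no weights in general, so the compactification is supplied by the minimal model program, and it may have several components. The logarithmic Bogomolov--Miyaoka--Yau inequality bounds the volumes of their log canonical classes by the Euler characteristic of the cobordism (Theorem \ref{T:bmy}). When the Milnor number is constant, these volumes vanish and all the components can be contracted (Theorem \ref{T:contract}). The main results follow in Section \ref{S:main}. Section \ref{S:comments} contains a quantitative version, and two local calculations are carried out in Section \ref{S:local}.


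\section{Classical results}\label{S:classical}

By a \emph{family of normal surface singularities} we mean a flat holomorphic map germ $f:(\X,0)\to(\C,0)$, together with a section $\sigma$ through $0$, such that $X_0=f^{-1}(0)$ is a normal surface and $f$ is smooth on
\[
U=\X\setminus\sigma .
\]
Then $\X$ and all the fibers $X_t$ are normal. Embed $\X$ in $\C^N\times\C$ so that $\sigma=\{0\}\times\C$. Choose a closed Milnor ball $B$ for $X_0$, then a small disk $\Delta$, and take the representative of $\X$ in $B\times\Delta$. We will shrink $B$ and $\Delta$ without comment. The pairs $(X_t,\sigma(t))$ form a locally trivial fibration over the punctured disk $\Delta^*$, and the boundaries $\partial X_t$ form a trivial fibration over $\Delta$.

Fix $t\ne 0$. Removing a small ball around $\sigma(t)$ from $X_t$ leaves a compact cobordism $W$ between the link $\Sigma_t$ of $(X_t,\sigma(t))$ and the link $\Sigma_0$ of $(X_0,0)$. We call the family \emph{acyclic} if $X_t$ has the rational homology of a point. In that case, excision and Lefschetz duality give
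\begin{equation}\label{E:acyclic}
H_*(W,\Sigma_t;\Q)=0,\qquad H^*(W,\Sigma_0;\Q)=0,\qquad \chi(W)=0 .
\end{equation}
Note that a base change $t\mapsto t^k$ does not alter $X_t$ or $W$.

If $X_0$ is an isolated complete intersection, the nearby fiber $X_t$ of any deformation is homotopy equivalent to a bouquet of $2$--spheres, and
\begin{equation}\label{E:mu}
b_2(X_t)\;=\;\mu(X_0,0)-\sum_{x\in X_t}\mu(X_t,x);
\end{equation}
see \cite[Chapter 5]{Looijenga}. If the Milnor number is constant along a section, then $X_t$ has no singular points off the section and is contractible. Thus a $\mu$--constant family is an acyclic family in our sense.

We will use two inequalities for Euler characteristics. By Greuel and Steenbrink \cite{GS}, the Milnor fiber $F$ of a smoothing of a normal surface singularity has $b_1(F)=0$. Since $F$ is connected and has the homotopy type of a $2$--complex,
\begin{equation}\label{E:gs}
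\chi(F)\ge 1 .
\end{equation}
Next, let $V$ be a normal projective surface and $D$ a reduced curve such that $(V,D)$ is divisorial log terminal (dlt) and $K_V+D$ is nef. The singular points $x$ of $V\setminus D$ are quotient singularities; let $G_x$ be their local groups. The logarithmic Bogomolov--Miyaoka--Yau inequality \cite{Miyaoka}, \cite[Chapter 10]{FA}, \cite{Langer} states that
\begin{equation}\label{E:bmy}
\frac13\,(K_V+D)^2\;\le\;\chi(V\setminus D)-\sum_x\Big(1-\frac1{|G_x|}\Big)\;\le\;\chi(V\setminus D).
\end{equation}

A \emph{model} is a projective bimeromorphic morphism $\pi:\Z\to\X$ from a normal threefold which is an isomorphism over $U$. Its fibers over $\Delta$ are denoted by $Z_t$. An exceptional prime divisor of $\pi$ maps either onto $\sigma$ or to the point $0$, and is called horizontal or vertical accordingly. We write $\E$ for the sum of the horizontal ones, $V=\sum V_i$ for the sum of the vertical ones, and $S$ for the strict transform of $X_0$.

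For $x\in\pi^{-1}(0)$, take a small ball $B_x$ around $x$ and a much smaller $t\neq 0$, and put
\[
e(x)=\chi\big(B_x\cap Z_t\cap U\big).
\]
The function $e$ is constructible. Since nearby cycles commute with proper direct images, we have A'Campo's formula \cite{ACampo}, \cite[Chapter 4]{Dimca} in the form of an Euler integral,
\begin{equation}\label{E:acampo}
\chi(W)\;=\;\chi\big(X_t\setminus\sigma(t)\big)\;=\;\int_{\pi^{-1}(0)} e\; d\chi .
\end{equation}

Finally, we need the following facts from threefold birational geometry. Our terminology is that of \cite{KM}, and everything is understood near $\pi^{-1}(0)$.

\begin{enumerate}
\item[(SR)] After a base change, there is a smooth model for which $Z_0$ is reduced and $Z_0+\E$ has simple normal crossings. See \cite{KKMS}, \cite[Theorem 7.17]{KM}, and \cite{EH} for analytic spaces.
\item[(MMP)] Let $\Z$ be a $\Q$--factorial model and $(\Z,\Theta)$ a dlt pair. Every $(K_\Z+\Theta)$--negative extremal ray over $\X$ is spanned by a curve $C$ with $(K_\Z+\Theta)\cdot C\ge -6$. The associated divisorial contraction or flip exists and yields another $\Q$--factorial dlt pair. A Cartier divisor which is trivial on the ray descends to the target of the contraction. Every sequence of such steps is finite. See \cite{KM,FA}, and \cite{DH,Fujino} for analytic spaces.
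\item[(Neg)] If $G$ is an exceptional $\Q$--Cartier divisor for a projective bimeromorphic morphism of normal spaces and $-G$ is relatively nef, then $G$ is effective. Each fiber is either contained in the support of $G$ or disjoint from it \cite[Lemma 3.39]{KM}.
\end{enumerate}


\section{Compactification of the Milnor fiber}\label{S:compact}

Suppose for a moment that the equations of $\X$ are weighted homogeneous, with positive weights $w_1,\dots,w_N$ on $\C^N$ and weight one on $t$. The exceptional divisor of the weighted blow-up of $0\in\X$ is then the closure of the affine surface $X_1$ in $\mathbb P(w_1,\dots,w_N,1)$. This is Pinkham's compactification \cite{Pinkham}, and for Brieskorn--Hamm singularities it is the surface used in \cite{LLS}. For a general family, the vertical divisors of a suitable model will play its role.

Throughout this section, we assume that $(X_t,\sigma(t))$ is not a quotient singularity for $t\neq0$. Smooth points count as quotient singularities.

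Make a base change, take a model as in (SR), and run the minimal model program over $\X$ with boundary $Z_0+\E$. The result is a $\Q$--factorial model $\Z$ such that $Z_0=S+V$ is reduced, the pair $(\Z,Z_0+\E)$ is dlt, and
\[
L\;=\;K_\Z+\E\;\sim\;K_\Z+Z_0+\E
\]
is nef over $\X$. We call $\Z$ a \emph{minimal model} of the family. Observe that $\E\ne0$. Otherwise $X_t$ would be isomorphic to $Z_t$ for $t\neq 0$, hence log terminal, and log terminal surface singularities are quotient singularities.

Each $V_i$ is a normal projective surface. Let $D_i\subset V_i$ be the curve cut out by the other components of $Z_0+\E$. This divisor has normal crossings at the general points of $D_i$, and $V_i$ is Cartier away from $D_i$. Therefore adjunction gives
\[
L|_{V_i}\;=\;K_{V_i}+D_i ,
\]
and the pair $(V_i,D_i)$ is dlt with $K_{V_i}+D_i$ nef.

\begin{theorem}\label{T:bmy}
Let $\Z$ be a minimal model such that $\pi^{-1}(0)\subset\E\cup V$. Then
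\[
\chi(W)\;\ge\;\frac13\,\sum_i\,(K_{V_i}+D_i)^2\;\ge\;0 .
\]
\end{theorem}

The proof uses the following local statement, whose verification is deferred to Section \ref{S:local}.

\begin{lemma}\label{L:corner}
If a point $x\in\pi^{-1}(0)$ of a minimal model lies on at least two components of $Z_0+\E$, then $e(x)=0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:bmy}]
By assumption, a point of $\pi^{-1}(0)$ either lies on two components of $Z_0+\E$ or belongs to one of the disjoint sets $V_i\setminus D_i$. Points of the first kind do not contribute to \eqref{E:acampo}, by Lemma \ref{L:corner}. Near a point $x\in V_i\setminus D_i$, the map $\Z\to\Delta$ is a smoothing of the normal germ $(V_i,x)$. Hence $e(x)=1$ if $V_i$ is smooth at $x$, and $e(x)\ge1$ at the finitely many remaining points by \eqref{E:gs}. It follows that $\chi(W)\ge\sum\chi(V_i\setminus D_i)$, and \eqref{E:bmy} completes the proof.
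\end{proof}

The hypothesis of Theorem \ref{T:bmy} could fail only because of exceptional curves that lie on no exceptional divisor. Acyclic families have no such curves.

\begin{lemma}\label{L:divisorial}
Let $\pi:\Z\to\X$ be a $\Q$--factorial model of an acyclic family, with $\E\ne0$. Then $\pi^{-1}(\sigma)=\E\cup V$.
\end{lemma}

\begin{proof}
All cohomology is taken with rational coefficients. Let $U_0$ and $U^*$ be the parts of $U$ over $0$ and over $\Delta^*$, and let $\partial$ denote the intersection with $\partial B\times\Delta$. The conic structure of $X_0$ gives $H^*(U_0,\partial U_0)=0$. The Serre spectral sequence of $U^*\to\Delta^*$ and \eqref{E:acyclic} give $H^*(U^*,\partial U^*)=0$. Since $U_0$ is a smooth divisor in the manifold $U$, there is a Gysin sequence
\[
H^{j-2}(U_0,\partial U_0)\longrightarrow H^j(U,\partial U)\longrightarrow H^j(U^*,\partial U^*),
\]
and so $H^*(U,\partial U)=0$. As $\partial U\cong\Sigma_0\times\Delta$, the restriction $H^2(U)\to H^2(\Sigma_0)$ is an isomorphism.

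Let $H$ be a $\pi$--ample line bundle on $\Z$. Choose a resolution $\rho:\Y\to\Z$ which is an isomorphism over $U$, such that $\Y\setminus U$ is a divisor and the strict transform $\tilde S$ of $X_0$ is smooth. The intersection form of $\tilde S$ is negative definite, so the restriction $H^2(\tilde S)\to H^2(\Sigma_0)$ is zero. Hence $c_1(\rho^*H)$ vanishes on $\Sigma_0$, and therefore on $U$. It follows that $c_1(\rho^*H)=-[G]$ for a $\Q$--divisor $G$ supported on $\Y\setminus U$.

By (Neg), $G$ is effective. The divisor $\rho_*G$ is $\Q$--Cartier, and $G=\rho^*\rho_*G$ by (Neg) again, because the difference is exceptional and numerically trivial over $\Z$. Thus $\rho_*G\cdot C=-H\cdot C<0$ for every curve $C$ contracted by $\pi$, so $C$ lies in the support of $\rho_*G$, which is contained in $\E\cup V$. Since $\E\neq0$, every fiber of $\pi$ over $\sigma$ is connected and of positive dimension. It is therefore a union of such curves.
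\end{proof}

\begin{theorem}\label{T:contract}
After a base change, an acyclic family has a $\Q$--factorial model $\Z$ with the following properties: $Z_0=S$ is reduced and irreducible, $\pi^{-1}(\sigma)=\E$, the pair $(\Z,\E)$ is dlt, and the pair $(\Z,S+\E)$ is log canonical.
\end{theorem}

\begin{proof}
Start with a minimal model. Formula \eqref{E:acyclic}, Lemma \ref{L:divisorial} and Theorem \ref{T:bmy} show that
\begin{equation}\label{E:zero}
L^2\cdot V_i\;=\;(K_{V_i}+D_i)^2\;=\;0\quad\text{for all } i .
\end{equation}
Choose $m\geq 1$ such that $mL$ is Cartier, and put $\epsilon=1/(6m+1)$. Suppose that $L+\epsilon V$ is negative on an extremal ray. Since $L$ is nef, both $V$ and $L+V=K_\Z+\E+V$ are negative on it. The pair $(\Z,\E+V)$ is dlt, so by (MMP) the ray is spanned by a curve $C$ with $(L+V)\cdot C\ge-6$. If $L\cdot C$ were positive, we would have
\[
(L+\epsilon V)\cdot C\;=\;(1-\epsilon)\,L\cdot C+\epsilon\,(L+V)\cdot C\;\ge\;\frac{1-\epsilon}m-6\epsilon\;=\;0,
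\]
a contradiction. Hence $L\cdot C=0$.

Perform the contraction or flip of this ray. All the contracted curves lie in $V$, so nothing changes over $\Delta^*$. The new divisor $L$ is nef, $mL$ is Cartier, and the old and new $L$ have the same pullback to a common resolution. In particular, $(\Z,Z_0+\E)$ remains log canonical, and \eqref{E:zero} persists in the form $L^2\cdot V_i=0$ for the surviving $V_i$. The pair $(\Z,\E+V)$ remains dlt, so we can repeat the procedure. After finitely many steps, $L+\epsilon V$ is nef.

We claim that now $V=0$. Suppose not. Since $Z_0$ is connected, $V$ restricts to a non-zero effective $\Q$--Cartier divisor on the normalization of $S$. This divisor is exceptional over $X_0$, so the effective cycle $\Gamma=V\cdot S$ satisfies
\[
V\cdot\Gamma<0 .
\]
The divisors $L$ and $L+\epsilon V$ are nef on the projective surfaces $V_i$, and $S+V$ is principal. Therefore
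\[
0\;\le\;(L+\epsilon V)\cdot L\cdot V\;=\;\epsilon\,L\cdot V\cdot V\;=\;-\epsilon\,L\cdot\Gamma .
\]
Since $L$ is nef, $L\cdot\Gamma=0$. But then $(L+\epsilon V)\cdot\Gamma=\epsilon\,V\cdot\Gamma<0$, which contradicts nefness. This proves the claim. The equality $\pi^{-1}(\sigma)=\E$ now follows from Lemma \ref{L:divisorial}.
\end{proof}


\section{Simultaneous resolution and topological triviality}\label{S:main}

\subsection{The statement}
A \emph{simultaneous good resolution} is a proper bimeromorphic morphism $\rho:\M\to\X$ which is an isomorphism over $U$ and has the following properties. The space $\M$ is smooth over $\Delta$. The set $\A=\rho^{-1}(\sigma)$ is a divisor with smooth components $\A_j$. Near each point of $\A$ there are coordinates $(t,u,v)$ in which $\A$ is $\{u=0\}$ or $\{uv=0\}$. The fibers $M_t\to X_t$ are then good resolutions, all with the same weighted dual graph.

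\begin{theorem}\label{T:main}
Let $\X\to\Delta$ be a family of normal surface singularities such that $(X_t,\sigma(t))$ is not a quotient singularity for $t\ne0$. The following are equivalent:
\begin{enumerate}
\item[(a)] the family is acyclic;
\item[(b)] the family has a simultaneous good resolution;
\item[(c)] there is a homeomorphism $\X\to X_0\times\Delta$ over $\Delta$ taking $\sigma$ to $\{0\}\times\Delta$.
\end{enumerate}
If they hold, then $W$ is diffeomorphic to $\Sigma_0\times[0,1]$.
\end{theorem}

\noindent
No base change is needed in (b). We first show how this theorem answers the question from the introduction.

\subsection{Complete intersections}

\begin{theorem}\label{T:icis}
Let $(X_t,0)\subset(\C^N,0)$ be a flat one-parameter family of isolated complete intersection surface singularities with constant Milnor number. Then the family has a simultaneous good resolution and is topologically trivial. If $N\ge4$, then the pairs $(S^{2N-1},\Sigma_t)$ and $(S^{2N-1},\Sigma_0)$ are diffeomorphic for small $t$. In particular, the germs $(\C^N,X_t)$ and $(\C^N,X_0)$ are homeomorphic.
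\end{theorem}

\begin{proof}
By \eqref{E:mu}, the family is acyclic. If $(X_t,0)$ is not a quotient singularity for $t\neq 0$, Theorem \ref{T:main} applies.

Otherwise $(X_t,0)$, being Gorenstein, is smooth or Du Val. In the smooth case $\mu=0$ and $X_0$ is smooth too. In the Du Val case, the Milnor fiber of $(X_t,0)$ embeds in that of $(X_0,0)$, with quotient homotopy equivalent to the contractible space $X_t$. The two Milnor lattices therefore coincide and are negative definite. Durfee's formula $2p_g=\mu_0+\mu_+$ \cite{Durfee} shows that $X_0$ is rational, hence Du Val. In the semi-universal deformation of a Du Val singularity, every other fiber has only singular points of smaller Milnor number. So in these cases the family is analytically trivial.

In all cases, $W$ is a product. It is then a smooth concordance in $S^{2N-1}\times[0,1]$ between embeddings with images $\Sigma_t$ and $\Sigma_0$. For $N\ge4$ the codimension is at least four, and Hudson's theorem \cite{Hudson} says that concordant embeddings of codimension at least three are ambient isotopic. The last assertion follows from the conic structure of the germs.
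\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
We need one more local statement, also proved in Section \ref{S:local}.

\begin{lemma}\label{L:product}
Let $\Z$ be a model as in Theorem \ref{T:contract}, and let $x\in\pi^{-1}(0)$. Then one of the following holds.
\begin{enumerate}
\item[(i)] We have $e(x)=0$, and the germ of $(\Z,\E)$ at $x$ is isomorphic over $\Delta$ to
\[
\big(\C^2,\{u=0\}\big)/\Gamma\,\times\,\Delta\qquad\text{or}\qquad\big(\C^2,\{uv=0\}\big)/\Gamma\,\times\,\Delta,
\]
where $\Gamma$ is a finite diagonal group without reflections. In the second case, the two branches lie on different components of $\E$.
\item[(ii)] We have $e(x)>0$.
\end{enumerate}
Alternative \textup{(i)} holds for all but finitely many $x$.
\end{lemma}

Assume (a). Make a base change of some degree $k$ and take a model as in Theorem \ref{T:contract}. By Lemma \ref{L:product}, the integral in \eqref{E:acampo} is the sum of the positive numbers $e(x)$ over the points of type (ii). Since $\chi(W)=0$, there are no such points. Thus $(\Z,\E)$ is locally a product, and $\Z$ is singular only along finitely many sections. Near each of these, take the minimal toric resolution of $\C^2/\Gamma$ times $\Delta$. This gives a simultaneous good resolution $\M$ of the base-changed family.

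We next remove the base change. Suppose that $M_0$ is not the minimal good resolution of $X_0$. Then it contains a $(-1)$--curve whose contraction is still a good resolution. The corresponding component $\A_j$ is a $\mathbb P^1$--bundle over $\Delta$, and contracting it \cite{FN} gives another simultaneous good resolution. We may therefore assume that $M_0$ is the minimal good resolution. The same is then true of every $M_t$, since minimality can be read from the dual graph.

The Galois group $\mu_k$ of the base change acts on $\M$ over $\Delta^*$, by uniqueness of the minimal good resolution. It permutes the $\A_j$ and preserves the intersection matrix of their fibers. This matrix is negative definite and independent of $t$. By averaging, we can thus find an invariant divisor $G=\sum m_j\A_j$, with all $m_j>0$, which is negative on every exceptional curve of every fiber. Then $-G$ is $\rho$--ample, and $\M$ is the relative Proj of the invariant algebra $\bigoplus_{n\geq 0}\rho_*\mathcal O_\M(-nG)$. Hence the action extends to all of $\M$.

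The action on $M_0$ covers the identity of $X_0$, so it is trivial. In particular, each $\A_j$ is invariant. By averaging, the coordinates $u$ and $v$ near any point of $\A\cap M_0$ can be chosen invariant. The quotient $\M/\mu_k$ then has local coordinates $(t^k,u,v)$ and is a simultaneous good resolution of the original family. This proves (b).

Assume (b). Using a partition of unity, lift the coordinate vector fields of $\Delta$ to vector fields on $\M$ tangent to $\A$ and to the boundary. Their flows trivialize the pair $(\M,\A)$ over $\Delta$, and collapsing the fibers of $\A$ gives (c). Since $X_0$ is a cone, (c) implies (a).

It remains to show that $W$ is a product. Choose $G$ as above so that $\mathcal O_\M(-G)$ is generated by functions $h_1,\dots,h_n$ on $\X$, and put $r=\sum|h_i|^2$. Near a point of $\A$ we have $r=|u|^{2a}|v|^{2b}\varphi$, where $a>0$, $b\ge0$, and $\varphi$ is smooth and positive. Hence $u\,\partial_u\log r$ is close to $a$ there. By compactness of $\A\cap M_0$, there is a $\delta>0$ such that $r|_{X_t}$ has no critical values in $(0,\delta]$ for all small $t$.

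Given two non-negative real analytic functions vanishing only at an isolated singular point, the region between a small level set of one and a much smaller level set of the other is a product; see \cite[Chapter 2]{Looijenga}. Now cut $W$ along $r=\delta$ and $r=\delta'$, where $0<\delta'\ll\delta$. The outer piece is diffeomorphic to $X_0\cap\{r\ge\delta\}$, which is a product by the fact just quoted. The middle piece is a product because $r$ has no critical points on it. The inner piece is a product by the same fact applied to $(X_t,\sigma(t))$. \qed


\section{Comments and generalizations}\label{S:comments}

Quotient singularities must be excluded in Theorem \ref{T:main}. The cone over the rational normal quartic has a smoothing whose Milnor fiber is the complement of a conic in $\mathbb P^2$, a rational homology ball. This family is acyclic but not topologically trivial. We do not know whether the exclusion can be dropped when $X_t$ is assumed to be contractible.

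Theorem \ref{T:icis} shows that the resolution graph is constant in a $\mu$--constant family. Hence so are the Casson invariant and all the Floer homology groups of the link, whenever they are defined.

Our argument also says something when the Milnor number drops. Recall Wahl's characteristic number \cite{Wahl} of a normal surface singularity, $\vol(X)=-P\cdot P$. Here $P$ is the nef part of the Zariski decomposition of $K+E$ on a good resolution with reduced exceptional curve $E$.

\begin{proposition}\label{P:vol}
Consider a family of isolated complete intersection surface singularities such that $X_0$ is not log canonical and, for $t\neq0$, the fiber $X_t$ has exactly one singular point $\sigma(t)$, which is not Du Val. Then
\[
0\;\le\;\vol(X_0)-\vol(X_t)\;\le\;3\,\big(\mu(X_0)-\mu(X_t)\big).
\]
\end{proposition}

\begin{proof}
On a minimal model, write $K_\Z+Z_0+\E=\pi^*(K_\X+X_0)-G$. Then $G$ is exceptional and $L\equiv-G$. Moreover $G\neq0$, since otherwise $X_0$ would be log canonical by adjunction. By (Neg), the support of $G$ contains $\pi^{-1}(0)$, so Theorem \ref{T:bmy} applies.

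The pairs $(Z_t,\E|_{Z_t})$ and $(S,(\E+V)|_S)$ are dlt, their boundaries are the full exceptional curves, and their log canonical classes are nef. These classes therefore pull back to the nef parts $P$, and we get $\vol(X_t)=L\cdot G\cdot Z_t$ and $\vol(X_0)=L\cdot G\cdot S$. Since the support of $G$ is proper over $\Delta$,
\[
\vol(X_t)\;=\;L\cdot G\cdot(S+V)\;=\;\vol(X_0)-\sum_i\,(K_{V_i}+D_i)^2 .
\]
Finally, $\chi(W)=\mu(X_0)-\mu(X_t)$ by \eqref{E:mu}.
\end{proof}

\begin{remark}
Two ingredients of the proof have well known antecedents. Applying the threefold minimal model program to deformations of surface singularities is due to Koll\'ar and Shepherd-Barron \cite{KSB}, and Okuma \cite{Okuma} related the constancy of $\vol$ to simultaneous resolution for Gorenstein singularities. Playing a small Euler characteristic against \eqref{E:bmy} is standard in the theory of homology planes; see Miyanishi and Tsunoda \cite{MT} and Palka \cite{Palka}. Theorem \ref{T:main} can be viewed as a local counterpart of the structure theory in \cite{Palka} for rational homology planes with a non-quotient singularity. Local forms of \eqref{E:bmy} were studied by Wahl \cite{Wahl2}.
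\end{remark}


\section{Local Euler characteristics}\label{S:local}

In this section, we prove Lemmas \ref{L:corner} and \ref{L:product}. Both proofs use the same covering construction.

Let $\Z$ be a $\Q$--factorial model with $Z_0$ reduced, and let $x\in\pi^{-1}(0)$. The components of $Z_0+\E$ through $x$ generate a finite subgroup of the local class group at $x$. This subgroup defines a finite abelian cover of germs
\[
(\tilde\Z,\tilde x)\longrightarrow(\Z,x),
\]
with Galois group $\Gamma$, which is \'etale in codimension one and on which all these components become Cartier. We denote pullbacks by a tilde. Such covers preserve the properties of being log canonical and purely log terminal (plt) \cite[Proposition 5.20]{KM}. By purity of the branch locus, the cover is \'etale over the manifold $U$. Hence
\begin{equation}\label{E:cover}
e(\tilde x)\;=\;|\Gamma|\cdot e(x),
\end{equation}
where $e(\tilde x)$ is defined using the preimage of $U$.

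\begin{proof}[Proof of Lemma \ref{L:corner}]
We first show that $\tilde\Z$ is smooth at $\tilde x$ and that $\tilde Z_0+\tilde\E$ has normal crossings there. If $x$ lies on three components, it is a log canonical center of the dlt pair $(\Z,Z_0+\E)$. The pair then has normal crossings at $x$, and $\Gamma$ is trivial.

Suppose that $x$ lies on exactly two components, $Q$ and $R$. The pair $(\Z,Q)$ is plt, so $(\tilde\Z,\tilde Q)$ is plt and $\tilde Q$ is normal. The point $x$ is not a log canonical center, so adjunction of $(\Z,Q+R)$ to $Q$ gives a pair which is plt near $x$. Its pullback to $\tilde Q$ is the pair $(\tilde Q,\tilde R|_{\tilde Q})$, which is therefore plt as well. Thus $\tilde R|_{\tilde Q}$ is a smooth curve. This curve is cut out in $\tilde\Z$ by the two equations of $\tilde Q$ and $\tilde R$. So $\tilde\Z$ is smooth, and these equations are part of a coordinate system.

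In either case, there are coordinates at $\tilde x$ in which $t=z_1\cdots z_a$ and $\tilde\E=\{z_{a+1}\cdots z_b=0\}$, with $1\le a\le b$ and $b\ge2$. The space defining $e(\tilde x)$ is then homotopy equivalent to a torus of dimension $b-1\ge1$. Hence $e(\tilde x)=0$, and $e(x)=0$ by \eqref{E:cover}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:product}]
The pair $(\Z,S)$ is plt. Indeed, outside $\E$ both $\Z$ and $S$ are smooth. No log canonical center of $(\Z,S)$ can lie in $\E$, because $\E$ is $\Q$--Cartier and $(\Z,S+\E)$ is log canonical. It follows that $(\tilde\Z,\tilde S)$ is plt and $\tilde S$ is normal.

Let $C=\tilde\E|_{\tilde S}$. This is a Cartier divisor on $\tilde S$, and $(\tilde S,C)$ is log canonical by adjunction. So $C$ is reduced, and it is either smooth or has an ordinary node at $\tilde x$; see \cite[Theorem 4.15]{KM}. Each component of $\E$ through $x$ contributes at least one branch to $C$. There are three cases.

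First, suppose that $C$ is smooth. It is cut out by $t$ and an equation $u$ of $\tilde\E$, so $\tilde\Z$ is smooth with coordinates $(t,u,v)$. The group $\Gamma$ fixes $t$, and we may choose $u$ and $v$ to be eigenfunctions. There are no reflections in $\Gamma$ because the cover is \'etale in codimension one. This is the first normal form in (i). The space defining $e(\tilde x)$ is homotopy equivalent to a circle, so $e(x)=0$. This case includes all points where both $S$ and the reduced curve $S\cap\E$ are smooth, hence all but finitely many $x$.

Second, suppose that $C$ has a node and that two components of $\E$ pass through $x$. Their pullbacks have equations $u$ and $v$, which we take to be eigenfunctions of $\Gamma$. Each of them cuts out one smooth branch of $C$ on $\tilde S$. So $\tilde S$ and $\tilde\Z$ are smooth, and $(t,u,v)$ are coordinates because the branches are transverse. This is the second normal form in (i). The space defining $e(\tilde x)$ is homotopy equivalent to a $2$--torus, so again $e(x)=0$.

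Third, suppose that $C$ has a node and that only one component of $\E$ passes through $x$. Then the dlt pair $(\Z,\E)$ is plt near $x$. Hence $(\tilde\Z,\tilde\E)$ is plt and the surface $\tilde\E$ is normal. For small $t\ne0$, its fiber $\tilde E_t$ is therefore smooth. Being the Milnor fiber of a node, $\tilde E_t$ is an annulus. The surface $\tilde Z_t$ is smooth along its smooth Cartier divisor $\tilde E_t$, and it is smooth elsewhere because the cover is \'etale over $U$. So $\tilde Z_t$ is the Milnor fiber of a smoothing of the normal germ $\tilde S$. By \eqref{E:gs} and \eqref{E:cover},
\[
|\Gamma|\cdot e(x)\;=\;\chi(\tilde Z_t)-\chi(\tilde E_t)\;\ge\;1,
\]
which is alternative (ii).
\end{proof}


\end{document}
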